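\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\KK}{\mathbb K}
\newcommand{\BB}{\mathbb B}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\kg}{\mathfrak g}
\newcommand{\sa}{\mathsf a}
\newcommand{\sw}{\mathsf w}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
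\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Self-similar measures on horospheres]{Effective equidistribution of self-similar measures on horospherical subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that expanding translates of a Zariski dense self-similar measure on a horospherical subgroup equidistribute exponentially fast in an irreducible arithmetic quotient of a semisimple Lie group. The group need not be simple, the horospherical subgroup need not be abelian, and no separation or dimension condition is imposed. We deduce the Khintchine dichotomy for self-similar measures over every number field, and on the flag variety of every maximal rational parabolic subgroup.

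The proof uses no projection theorem. It combines a convexity property of local information on the symmetric space with a flattening estimate on nilpotent groups.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\mathbf G\subset\SL_d$ be a connected $\Q$-almost simple $\Q$-group such that $G=\mathbf G(\R)^\circ$ has no compact factors. Put $\Gamma=G\cap\SL_d(\Z)$ and $X=G/\Gamma$, and write $m_X$ for the invariant probability measure on $X$. Fix a nontrivial one-parameter subgroup $a_t=\exp(t\sa)$ with $\ad\sa$ diagonalizable over $\R$, and let
\[ U=\{u\in G: a_{-t}ua_t\to1\text{ as }t\to+\infty\} \]
be its unstable horospherical subgroup. We scale $\sa$ so that the least positive eigenvalue of $\ad\sa$ is $1$.

\begin{definition}\label{def: self-similar}
Let $M<G$ be a compact subgroup commuting with $(a_t)$. A probability measure $\sigma$ on $U$ is \emph{self-similar} if $\sigma=\sum_i p_i(\phi_i)_*\sigma$ for finitely many weights $p_i>0$ and maps
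\[ \phi_i(\xi)=h_i^{-1}\xi h_i\,b_i,\qquad h_i\in Ma_{\tau_i},\quad\tau_i>0,\quad b_i\in U. \]
It is \emph{non-degenerate} if its support is Zariski dense in $U$.
\end{definition}

\begin{remark}
If $U$ is a vector group on which $a_t$ acts by scalars, the $\phi_i$ are ordinary similarities, and non-degeneracy means that $\sigma$ is not carried by an affine hyperplane (Lemma \ref{lem: hyperplane}). Some condition of this kind is necessary. For a Hilbert modular group in $\SL_2(\R)^2$, with equal expansion in both factors, the translates of the diagonal of $U=\R^2$ through the identity coset stay in a closed $\SL_2(\R)$-orbit.
\end{remark}

For $x=g\Gamma$, let $\hgt(x)$ be the reciprocal of the length of a shortest nonzero vector of $g\Z^d$. Let $\norm f_{\Lip}$ be the sum of the supremum norm and the Lipschitz constant of $f$.

\begin{thm}\label{thm: equid}
Let $\sigma$ be a non-degenerate self-similar measure on $U$. There are $C,c>0$ such that, for all $x\in X$, $t\geq0$ and bounded Lipschitz $f:X\to\R$,
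\[ \Bigl|\int_U f(a_t\xi x)\dd\sigma(\xi)-m_X(f)\Bigr|\leq C\norm f_{\Lip}\hgt(x)\,e^{-ct}. \]
\end{thm}

Mahler \cite{Mah84} asked how well points of the middle-third Cantor set can be approximated by rationals, and Kleinbock, Lindenstrauss and Weiss \cite[Question 10.1]{KLW04} asked for a Khintchine theorem for fractal measures. Theorem \ref{thm: equid} settles this problem for self-similar measures when $\Q$ is replaced by a number field $\KK$. Let $S$ be a nonempty set of archimedean places of $\KK$. Let $\KK_S=\prod_{v\in S}\KK_v$, of real dimension $d_S$, and embed $\KK$ in it diagonally. For $\alpha\in\KK^n$, let $H_\KK(\alpha)$ be the Weil height of $(\alpha:1)$ relative to $\KK$.

\begin{thm}\label{thm: number field}
Let $\sigma$ be the self-similar measure of finitely many contracting similarities of $\KK_S^n$ whose rotation parts lie in $\prod_{v\text{ real}}\mathrm{SO}(n)\times\prod_{v\text{ complex}}\mathrm U(n)$. Assume that $\sigma$ is not carried by a real affine hyperplane. Let $\psi:(0,\infty)\to(0,\infty)$ be non-increasing. Then the set of $\xi$ such that
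\[ \norm{\xi-\alpha}<\psi(H_\KK(\alpha))\quad\text{for infinitely many }\alpha\in\KK^n \]
has $\sigma$-measure $0$ if $\int_1^\infty T^n\psi(T)^{nd_S}\dd T$ converges, and $\sigma$-measure $1$ if it diverges.
\end{thm}

For instance, let $\KK\subset\R$ be any number field. Then almost every point of the Cantor set is $\psi$-approximable by elements of $\KK$ when $\int_1^\infty T\psi(T)\dd T=\infty$, and almost no point is otherwise. In this example $a_t$ lies in a single factor of $G$.

When $\sigma$ is replaced by a smooth measure, exponential equidistribution is due to Kleinbock and Margulis \cite{KM96}. For fractal measures, Simmons and Weiss \cite{SW19} related the translates to a random walk and proved that almost every trajectory equidistributes. Prohaska, Sert and Shi \cite{PSS23} extended this to more general groups. These results have no rate, and a rate is what the Khintchine dichotomy requires.

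Khalil and Luethi \cite{KL23} obtained a rate for rational systems of large dimension. The closest works to ours are those of B\'enard, He and Zhang \cite{BHZ26,BHZ25}, who prove Theorem \ref{thm: equid} for $G=\SL_{n+1}(\R)$ and $U=\R^n$, and Theorem \ref{thm: number field} for $\KK=\Q$. For that group they allow arbitrary lattices and systems that contract only on average, which we do not. Weighted translates of product measures in the space of lattices are treated in \cite{AG26}. B\'enard and He \cite{BH24,BH25} prove effective equidistribution for random walks on simple groups, but their walks are Zariski dense, whereas ours lie in a parabolic subgroup. To our knowledge, Theorem \ref{thm: equid} is new whenever $G$ is not simple or $U$ is not abelian, and Theorem \ref{thm: number field} is new for every $\KK\neq\Q$.

\bigskip
\noindent{\bf On the proof of Theorem \ref{thm: equid}.}
As in \cite{BHZ26,BHZ25}, we show that the random walk attached to $\sigma$ reaches almost full dimension, and conclude by mixing. Those papers raise the dimension with a supercritical projection theorem. This tool does not apply directly to a product of groups, since the adjoint action preserves each simple ideal.

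We follow instead the information $-\log\nu(B(y,e^{-n}))$ of a random point $y$ with law $\nu$, averaged over a long range of $n$. We first show that a step of the walk loses almost none of it. This is a version of the subcritical multislicing estimate of \cite{BH24,BH25}, and it also rests on submodularity. Our proof regards the averaged information as a function of the ellipsoid used to measure it. That function is almost convex on the symmetric space of $G$, by a mechanism familiar from discrete convex analysis \cite{Mur03}. Inductive means in the sense of Sturm \cite{Stu03} then give the estimate for all semisimple groups at once.

We next show that the information grows by a definite amount unless $\nu$ is already spread out along $U$. The growth measures how well the new position determines the step just taken, and so is a finite-scale analogue of Furstenberg entropy. It comes from a flattening estimate for $\sigma$. Since the information is bounded, the law must become spread out along $U$, and the flow then gives it almost full dimension. The first estimate preserves this dimension until the end of the walk.

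\bigskip
\noindent{\bf Applications to Diophantine approximation.}
Theorem \ref{thm: number field} is a special case of a result on flag varieties. Let $\mathbf P$ be a maximal proper parabolic $\Q$-subgroup of $\mathbf G$. Choose a $\Q$-representation $V$ and a rational vector $v_0$ such that $\mathbf P$ is the stabilizer of the line $[v_0]$. Fix a norm on $V$ and a $\Gamma$-invariant lattice in $V(\Q)$. We represent the rational points of $Y=\mathbf G/\mathbf P$ by primitive lattice vectors $v$, with height $H(v)=\norm v$.

Let $(\tilde a_t)$ be the connected $\Q$-split center of a Levi $\Q$-subgroup of $\mathbf P$, oriented to contract the unipotent radical of $\mathbf P$. Write $G=G'G''$ as an almost direct product of connected normal subgroups with $G'\neq1$. Accordingly $Y(\R)=Y'\times Y''$. The case $G'=G$ is allowed. Let $a_t$ be the component of $\tilde a_t$ in $G'$, normalized as above. The map $\xi\mapsto\xi^{-1}[v_0]$ identifies $U$ with the open cell of $Y'$. When the $Y'$-component of $v$ lies in this cell, we denote it by $\eta_v\in U$. Put
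\[ |\xi|=\inf\{e^{-t}:\norm{\Ad(a_t)\log\xi}\leq1\},\qquad \Delta=\operatorname{tr}(\ad\sa|_{\Lie U}). \]
Define $\chi>0$ by $a_tv_0=e^{-\chi t}v_0$, and let $\beta=\Delta/\chi$.

\begin{thm}\label{thm: flag}
Let $\sigma$ be a non-degenerate self-similar measure on $U$, and let $\psi:(0,\infty)\to(0,\infty)$ be non-increasing. Let $W(\psi)$ be the set of $\xi\in U$ such that $|\xi\eta_v^{-1}|<\psi(H(v))$ for infinitely many rational points $v$. Then
\[ \sigma(W(\psi))=\begin{cases}0&\text{if }\int_1^\infty T^{\beta-1}\psi(T)^\Delta\dd T<\infty,\\[2pt]
1&\text{if }\int_1^\infty T^{\beta-1}\psi(T)^\Delta\dd T=\infty.\end{cases} \]
\end{thm}

This covers Grassmannians over number fields and spheres. For $\mathbf G=\mathrm{SU}(2,1)$ it covers self-similar measures on the Heisenberg group. For Lebesgue measure, Khintchine theorems over number fields and on flag varieties are due to Cantor \cite{Can65} and de Saxc\'e \cite{Sax21} respectively. Our deduction uses the form of Dani's correspondence developed in \cite{Sax21}.

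\bigskip
\noindent{\bf Structure of the paper.}
Section \ref{sec: prelim} sets up the random walk and its basic estimates. Section \ref{sec: flattening} proves flattening. Section \ref{sec: information} shows that information is not lost, and Section \ref{sec: growth} shows that it grows. Theorem \ref{thm: equid} is proved in Section \ref{sec: proof}, and the applications in Section \ref{sec: khintchine}. Appendix \ref{sec: double} contains the correlation estimate used in the divergence case.

\medskip
\noindent{\bf Notations.}
Fix a Cartan decomposition $\kg=\Lie K\oplus\mathfrak p$ of $\kg=\Lie G$ with $M\subset K$ and $\sa\in\mathfrak p$. The associated inner product gives right-invariant metrics on $G$ and $U$, and a metric on $X$. Let $D=\dim G$, and let $\BB$ be the unit ball of $\kg$. We write $B(x,\rho)$ for balls in $X$, $B^U_\rho$ for balls about $1$ in $U$, and $\Leb$ for Haar measure on $U$. The injectivity radius satisfies $\inj(x)\gg\hgt(x)^{-C}$. The letters $C,c$ denote positive constants that may change from line to line. They, and all implied constants, may depend on the groups and on the system defining $\sigma$.

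\section{Preliminaries}\label{sec: prelim}

From now on $\sigma$ is a non-degenerate self-similar measure on $U$.

\subsection{Stopping times and the random walk}
The map $\phi_i$ contracts $U$ by a factor at most $e^{-\tau_i}$. Hence $\sigma$ has compact support, and is the law of $\lim_n\phi_{i_1}\cdots\phi_{i_n}(1)$ for independent letters $i_j$ with law $(p_i)$. For a word $\sw=i_1\dots i_n$ put
\[ \phi_\sw=\phi_{i_1}\circ\dots\circ\phi_{i_n},\quad \tau_\sw=\sum_j\tau_{i_j},\quad h_\sw=h_{i_n}\cdots h_{i_1},\quad g_\sw=(h_{i_n}b_{i_n})\cdots(h_{i_1}b_{i_1}). \]
Then $\phi_\sw(\xi)=h_\sw^{-1}\xi g_\sw$. Let $\sw_s$ be the shortest prefix of the random sequence with $\tau_{\sw_s}\geq s$, and let $\mu_s$ be the law of $g_{\sw_s}$. The letters following $\sw_s$ are independent of it, so $\sigma$ is stationary for the stopped system. Such stopping time measures are used in the same way in \cite[Section 2]{Zha26}.

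A \emph{step of length $s$} is a product $g$ of a bounded number of independent elements with laws $\mu_{s_1},\dots,\mu_{s_k}$, where $\sum s_j=s$. Let $M_+=M\cdot\{a_t:t\in\R\}$. We can write uniquely
\[ g=hb,\qquad h=za_s,\qquad z\in M_+,\quad b\in U. \]
Here $b$ lies in a fixed compact set, and $z$ lies in a compact set depending only on $k$. If $\xi'$ has law $\sigma$ and is independent of $g$, then
\begin{equation}\label{eq: stationarity}
\xi=h^{-1}\xi'g\ \text{ has law }\sigma,\qquad\dist(\xi,b)\ll e^{-s}.
\end{equation}
Similarly, if $g=g''g'$ is a product of steps and $g'=h'b'$ has length $s'$, then
\begin{equation}\label{eq: first block}
\dist(b,b')\ll e^{-s'}.
\end{equation}
The constants in \eqref{eq: stationarity} and \eqref{eq: first block} do not depend on $k$.

\subsection{Regularity}
Polynomials on $U$ are taken in exponential coordinates. We put $\norm P_\sigma=\sup_{\supp\sigma}|P|$, which is a norm by non-degeneracy. For the Euclidean case of the next lemma, see \cite[Section 4]{BHZ25}.

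\begin{lemma}\label{lem: polynomial}
For every $l$ there are $C,\gamma>0$ such that, for all polynomials $P\neq0$ of degree at most $l$, all words $\sw$ and all $\epsilon>0$,
\[ \sigma\{|P\circ\phi_\sw|\leq\epsilon\norm{P\circ\phi_\sw}_\sigma\}\leq C\epsilon^\gamma. \]
\end{lemma}

\begin{proof}
Weight the coordinates by the eigenvalues of $\ad\sa$. The polynomials of weighted degree at most a given bound form a finite-dimensional space, on which each map $P\mapsto P\circ\phi_i$ acts invertibly. It suffices to treat $P$ in this space and $\sw$ empty.

We have $\norm{P\circ\phi_i}_\sigma\geq c\norm P_\sigma$. By equicontinuity, there is $k$ such that every $P$ admits a word $\sw(P)$ of length $k$ with $|P|\geq\frac12\norm P_\sigma$ on $\phi_{\sw(P)}(\supp\sigma)$. Read the random sequence in blocks of $k$ letters, and let $P_j$ be $P$ composed with the maps of the first $j$ blocks. Given these blocks, the next one is $\sw(P_j)$ with probability at least $p=\min p_i^k$. So $|P(\xi)|\geq\frac12c^{kn}\norm P_\sigma$ with probability at least $1-(1-p)^n$, for every $n$.
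\end{proof}

Let $P^-$ be the connected subgroup whose Lie algebra is the sum of the non-positive eigenspaces of $\ad\sa$.

\begin{lemma}\label{lem: expansion}
Let $V$ be a finite-dimensional representation of $G$. Let $\pi$ be the spectral projection onto the non-negative eigenspaces of $\sa$ or, if $V$ is irreducible, onto its top eigenspace. Then $\sup_{\xi\in\supp\sigma}\norm{\pi(\xi v)}\gg\norm v$ for $v\in V$.
\end{lemma}

\begin{proof}
By compactness and Zariski density, it is enough to show that $Uv\subset\ker\pi$ forces $v=0$. The space $\ker\pi$ is $P^-$-invariant, and $P^-U$ is a neighborhood of $1$. So $Uv\subset\ker\pi$ implies $Gv\subset\ker\pi$, by analyticity. But $\ker\pi$ contains no nonzero submodule. In the first case this is because $\sa$ has trace zero on every submodule, and in the second it follows from irreducibility.
\end{proof}

\subsection{Non-divergence}
We use the following case of \cite[Theorem 6.3]{KT07}. Let $\Sigma$ be a compact ultrametric space with a doubling probability measure of full support. Let $F:\Sigma\to\SL_d(\R)$ be continuous and $0<\rho\leq1$. Suppose that for each nonzero decomposable $w\in\bigwedge^j\Z^d$, the function $\norm{F(\cdot)w}$ has supremum at least $\rho$ and is $(C,\gamma)$-good. The latter means that, in every ball, it is below $\epsilon$ times its supremum on that ball with conditional probability at most $C\epsilon^\gamma$. Then $F(\cdot)\Z^d$ has a nonzero vector shorter than $\epsilon$ with probability $O((\epsilon/\rho)^\gamma)$.

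\begin{lemma}\label{lem: nondivergence}
For every step $g$, every $x\in X$ and every $R>0$,
\[ \PP(\hgt(gx)>R)\ll R^{-c}\hgt(x)^C. \]
\end{lemma}

\begin{proof}
By \eqref{eq: stationarity}, $\hgt(gx)\asymp\hgt(a_s\xi x)$ with $\xi$ of law $\sigma$. Write $x=g_0\Gamma$. Apply the theorem above to $F=a_s\xi g_0$ on the space of sequences of letters, where balls are cylinders and the Bernoulli measure is doubling. Goodness follows from Lemma \ref{lem: polynomial}. By Lemma \ref{lem: expansion} and Minkowski's theorem, $\sup\norm{Fw}\gg\norm{g_0w}\gg\hgt(x)^{-d}$.
\end{proof}

\subsection{Mixing}
Since $\Gamma$ is irreducible, there is an $L^2$-Sobolev norm $\mathcal S$ such that
\begin{equation}\label{eq: mixing}
|m_X((f_1\circ g)f_2)-m_X(f_1)m_X(f_2)|\ll\norm g^{-c}\mathcal S(f_1)\mathcal S(f_2)\qquad(g\in G);
\end{equation}
see \cite[Section 3]{KM99} and \cite{KS09}. By smoothing, the same holds with $\norm\cdot_{\Lip}$ in place of $\mathcal S$ and a smaller $c$.

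\begin{lemma}\label{lem: horosphere}
There is $\theta_0>0$ with the following property. Let $R\geq1$, $s\geq 0$ and $x,x'\in X$. If $\rho\geq e^{-\theta_0s}$ and $\rho/\inj(x)$ is small enough in terms of $R$, then
\[ \Leb\{u\in B^U_R:a_sux\in B(x',\rho)\}\ll_R\rho^D. \]
\end{lemma}

\begin{proof}
Call this set $\mathcal U$, and cover $B_R^U$ by $O_R(\rho^{-\dim U})$ balls $B^U_\rho u_0$. Consider the points $pux$, with $u\in\mathcal U\cap B^U_\rho u_0$ and $p$ in the $\rho$-ball of $P^-$. They form a set of measure $\gg\rho^{D-\dim U}\Leb(\mathcal U\cap B^U_\rho u_0)$, contained in $B(u_0x,2\rho)\cap a_{-s}B(x',2\rho)$. By \eqref{eq: mixing} this intersection has measure $\ll\rho^{2D}+e^{-cs}\rho^{-2}$, which is $O(\rho^{2D})$ if $\theta_0$ is small. Now sum over $u_0$.
\end{proof}

\section{Flattening on the horospherical subgroup}\label{sec: flattening}

Let $\zeta_r$ be the uniform probability density on the $r$-ball about the identity. This section proves the following estimate.

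\begin{proposition}\label{prop: flattening}
For every $\kappa>0$ there is $c>0$ such that, for all small $r$ and all $\varphi\in L^2(U)$ vanishing outside a set of measure at most $r^\kappa$,
\[ \norm{\sigma*\zeta_r*\varphi}_2\leq r^c\norm\varphi_2. \]
\end{proposition}

For Euclidean similarities this follows from known Fourier estimates \cite{Tsu15,Kha23,BY26}. We begin with the abelianization, where we use the central limit theorem in the spirit of \cite{Hoc14}. Let $\check\sigma$ be the image of $\sigma$ under inversion.

\begin{lemma}\label{lem: abelian}
Let $U_1=U/[U,U]$ and $\epsilon>0$. For some $k$, the image of $(\check\sigma*\sigma)^{*k}$ in $U_1$ gives mass $O(r^{\dim U_1-\epsilon})$ to every ball of radius $r\leq1$.
\end{lemma}

\begin{proof}
The flow acts on $U_1$ by symmetric maps $A_t$ with eigenvalues at least $e^t$ for $t\geq0$. Write $\det A_t=e^{qt}$. Let $\bar\xi$ be the image of $\xi\sim\sigma$, and let $\bar\xi_t=\EE[\bar\xi\mid\sw_t]$. By self-similarity and non-degeneracy, $R_t=A_t(\bar\xi-\bar\xi_t)$ is uniformly bounded and has covariance at least $c\cdot\mathrm{Id}$ given $\sw_t$. For large $L$, the same is true of the conditionally centered vector
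\[ A_t(\bar\xi_{t+L}-\bar\xi_t)=R_t-A_{-L}R_{t+L}, \]
with constants independent of $L$.

Take $2k$ independent copies, half of them with a minus sign. Let $S$ and $S_t$ be the signed sums of the $\bar\xi$ and of the $\bar\xi_t$. Fix $v\in U_1$ and put $Y_j=(2k)^{-1/2}A_{jL}(S_{jL}-v)$. Then $Y_{j+1}=A_L(Y_j+Z_j)$. Given the past, $Z_j$ is a normalized sum of $2k$ independent, centered, bounded vectors with covariances bounded below. If $e^L\geq2$, then
\[ e^{-\norm{Y_{j+1}}}\leq e^{-\norm{Y_j}}F_{Y_j}(Z_j),\qquad F_y(z)=\exp\bigl(\norm z-\tfrac12\norm{A_L(y+z)}\bigr). \]
For a centered Gaussian $Z$ with the covariance of $Z_j$, we have $\EE F_y(Z)\leq Ce^{-qL}$, with $C$ independent of $y,k,L$. The functions $F_y$ are equicontinuous on compact sets and bounded by $e^{\norm z}$, and $e^{\norm{Z_j}}$ is uniformly integrable by Hoeffding's inequality. So, for $k$ large in terms of $L$, the central limit theorem bounds the conditional mean of $F_y(Z_j)$ by $2Ce^{-qL}$, uniformly in $y$ and in the past. Hence $\EE e^{-\norm{Y_j}}\leq(2Ce^{-qL})^j$.

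Since $A_{jL}(S-S_{jL})=O(k)$, we obtain
\[ \PP\bigl(\norm{A_{jL}(S-v)}\leq1\bigr)\ll_k(2C)^je^{-qjL}. \]
If $e^{-jL}<r\leq e^{-(j-1)L}$, an $r$-ball is covered by $O(r^{\dim U_1}e^{qjL})$ such ellipsoids. It remains to choose $L$ with $2C\leq e^{\epsilon L}$.
\end{proof}

Let $C^1U=U$, $C^{j+1}U=[U,C^jU]$ and $U_j=U/C^{j+1}U$.

\begin{lemma}\label{lem: coefficient}
Let $j\geq2$ and $Z=C^jU/C^{j+1}U$. Let $\pi$ be a unitary representation of $U_j$ in which $Z$ acts by the character $e^{i\eta\circ\log}$, with $\eta\neq0$. For bounded $B\subset U_{j-1}$ and unit vectors $v,w$,
\[ \int_B|\langle\pi(g)v,w\rangle|^2\dd g\ll_B\norm\eta^{-1}. \]
\end{lemma}

\begin{proof}
There is a unit vector $Y\in\Lie(C^{j-1}U_j)$ such that the linear form $\lambda=\eta([\,\cdot\,,Y])$ has norm $\gg\norm\eta$. Let $\mathsf E$ be the spectral resolution of $t\mapsto\pi(e^{tY})$, and put $I_n=[n,n+1)$. Every finite complex measure $\mu$ on $\R$ satisfies $\int_0^1|\widehat\mu|^2\ll\sum_n|\mu|(I_n)^2$. Therefore
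\[ \int_0^1|\langle\pi(e^{tY}g)v,w\rangle|^2\dd t\ll\sum_n\norm{\mathsf E(I_n)\pi(g)v}^2\norm{\mathsf E(I_n)w}^2. \]
As $[\log g,Y]$ is central, $\norm{\mathsf E(I_n)\pi(g)v}=\norm{\mathsf E(I_n+\lambda(\log g))v}$. The square of this has integral $O(\norm\eta^{-1})$ over any bounded set of $g$. Integrate over a bounded set containing $e^{-tY}B$ for all $t\in[0,1]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: flattening}]
On each $U_j$, with the quotient metric, put $\omega=\zeta_r*\check\sigma*\sigma*\zeta_r$. Let $(\mathrm B_j)$ be the proposition for the image of $\sigma$ in $U_j$. Let $(\mathrm A_j)$ be the statement that for every $\epsilon>0$ there is $k$ with $\norm{\omega^{*k}}_2\ll r^{-\epsilon}$ as $r\to0$. Lemma \ref{lem: abelian} gives $(\mathrm A_1)$.

First, $(\mathrm B_j)$ implies $(\mathrm A_j)$. Indeed, the set $\{\omega^{*i}>r^{-\epsilon}\}$ has measure at most $r^\epsilon$. Splitting $\omega^{*i}$ along it gives
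\[ \norm{\omega^{*(i+1)}}_2\leq r^{-\epsilon/2}+r^c\norm{\omega^{*i}}_2, \]
and we iterate, starting from $\norm\omega_2\leq r^{-D}$.

Next let $F\subset U_j$ have measure at most $r^\kappa$. The operator norm to be bounded in $(\mathrm B_j)$ is $\norm T^{1/2}$, where $T\varphi=1_F\cdot(\omega*(1_F\varphi))$. This operator is self-adjoint with non-negative kernel. Thus $\norm T^k=\norm{T^k}$ is at most the norm of $\varphi\mapsto\omega^{*k}*\varphi$ on $L^2(F)$. It suffices to bound the last norm by a positive power of $r$, for one $k$ depending on $\kappa$. Write $\Psi=\omega^{*k}$, and note that $\norm\varphi_1\leq r^{\kappa/2}\norm\varphi_2$. For $j=1$, Young's inequality and $(\mathrm A_1)$ give $(\mathrm B_1)$.

Now let $j\geq2$ and assume $(\mathrm A_{j-1})$. Put $\epsilon=\kappa/(8D)$. The image of $\zeta_r$ in $U_{j-1}$ is bounded by a constant times the corresponding density there. So we can choose $k$ such that the image $\bar\Psi$ of $\Psi$ in $U_{j-1}$ satisfies $\norm{\bar\Psi}_2\ll r^{-\epsilon}$. Decompose $L^2(U_j)$ according to the characters $\eta$ of $Z$, and let $\Pi$ be the projection to $\norm\eta\leq R:=r^{-\kappa/(2D)}$.

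Plancherel's formula on the cosets of $Z$ gives $\norm{\Pi\Psi}_2\ll R^{D/2}\norm{\bar\Psi}_2$. Hence
\[ \norm{\Pi(\Psi*\varphi)}_2\leq\norm{\Pi\Psi}_2\norm\varphi_1\ll r^{\kappa/4-\epsilon}\norm\varphi_2. \]
On a component with $\norm\eta>R$, Cauchy--Schwarz and Lemma \ref{lem: coefficient} show that convolution by $\Psi$ has norm $\ll\norm{\bar\Psi}_2R^{-1/2}\ll r^{\epsilon}$. This proves $(\mathrm B_j)$, and the induction ends with $U_j=U$.
\end{proof}

\section{The information function}\label{sec: information}

\subsection{Conventions}
In Sections \ref{sec: information}--\ref{sec: proof}, $\ell$ is a parameter tending to infinity. The lengths of steps, and the numbers $N,R$ below, are fixed positive multiples of $\ell$. An event holds \emph{with high probability} (w.h.p.) if it fails with probability $O(e^{-c\ell})$ for some $c>0$. For random variables, $A\lesssim B$ means that for each $\delta>0$ we have $A\leq B+\delta\ell$ w.h.p. Such a statement holds \emph{on} an event if failures outside that event are ignored. We only ever combine boundedly many such statements. By the inequalities of Jensen and Markov,
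\begin{equation}\label{eq: jensen}
\sup_n\EE\,e^{A_n-B_n}\ll1\quad\Longrightarrow\quad\int A_n\dd\mu(n)\lesssim\int B_n\dd\mu(n)
\end{equation}
for every probability measure $\mu$, and likewise on an event.

Fix an integer $k_0$ such that $\norm{\Ad a_{\ell/k_0}}\leq e^{\ell/3}$, and put $\theta=\min(\frac14,\frac{\theta_0}{2k_0})$. A point $y\in X$ is \emph{thick} if $\inj(y)\geq e^{-\theta\ell/2}$. In this section and the next, \emph{every random point of $X$ appearing in a statement is assumed to be thick w.h.p.} The estimates depend on its law only through this assumption.

\subsection{Two covering inequalities}
A \emph{body} is a compact symmetric convex neighborhood $E$ of $0$ in $\kg$, and $E\cdot y$ means $\exp(E)y$. A body is \emph{at scale $\rho$} if
\[ \rho^{3/2}\BB\subset E\subset\rho\BB,\qquad\rho\leq e^{-0.9\theta\ell}. \]
For vectors of size $O(\rho)$, the Baker--Campbell--Hausdorff correction is $O(\rho^2)$, so it lies in $o(1)E$ for every such $E$. If $y$ is thick, then $m_X(E\cdot y)\asymp\vol E$.

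\begin{lemma}\label{lem: covering}
Let $E$ be at scale $\rho$, let $L\geq1$ be fixed, and let $Y$ be a set of thick points. For finite measures $\nu,\nu'$ on $X$,
\[ \int_Y\frac{\nu'(LE\cdot y)}{\nu(E\cdot y)}\dd\nu(y)\ll_L\nu'(LE\cdot Y). \]
\end{lemma}

\begin{proof}
By Fubini's theorem it suffices to show that $\int_{LE\cdot x}\nu(E\cdot y)^{-1}\dd\nu(y)\ll_L1$ for each $x$. Cover $LE\cdot x$ by $O_L(1)$ sets $\exp(v+\frac14E)x$ with $v\in LE$. Each of them lies in $E\cdot y$ for all of its points $y$, so it contributes at most $1$.
\end{proof}

\begin{lemma}\label{lem: submodular}
Let $E,F$ be at the same scale, and let $\nu$ be a probability measure. Then
\[ \int_{\mathrm{thick}}\frac{\nu(E\cdot y)\,\nu(F\cdot y)}{\nu((E\cap F)\cdot y)\,\nu(20(E+F)\cdot y)}\dd\nu(y)\ll1. \]
\end{lemma}

\begin{proof}
Put $I=E\cap F$ and $S=E+F$. Define
\[ \Psi(x)=\frac{\nu(3E\cdot x)\,\nu(3F\cdot x)}{\nu(15S\cdot x)} \]
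when $x\in I\cdot y$ for some thick $y$, and $\Psi(x)=0$ otherwise, with $0/0=0$. For such $x$ and $y$ we have $\Psi(x)\geq\nu(E\cdot y)\nu(F\cdot y)/\nu(20S\cdot y)$. By Lemma \ref{lem: covering} with $\nu'=\Psi m_X$, our integral is $\ll m_X(\Psi)/\vol I$. Now
\[ m_X(\Psi)=\iint\int_{\Omega(y_1,y_2)}\frac{\dd m_X(x)}{\nu(15S\cdot x)}\dd\nu(y_1)\dd\nu(y_2), \]
where $\Omega(y_1,y_2)=3E\cdot y_1\cap3F\cdot y_2\cap\{\Psi>0\}$. Suppose that this set contains a point $x_0$. Then $y_2\in4S\cdot y_1$. By injectivity near $x_0$, the set lies in $7I\cdot x_0$, and on it $\nu(15S\cdot x)\geq\nu(4S\cdot y_1)$. Integrating first in $y_2$ gives $m_X(\Psi)\ll\vol I$.
\end{proof}

\subsection{Averaging over scales}
Fix a smooth probability density $\varpi$ supported in $[1,1.1]$. For $N\geq\theta\ell$ put $\varpi_N(n)=N^{-1}\varpi(n/N)$. Given a random point $y$ with law $\nu$, define the random variables
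\[ J_y(E)=-\int\log\nu(e^{-n}E\cdot y)\,\varpi_N(n)\dd n,\qquad\Phi_N(y)=J_y(\BB). \]
The function $J=J_y$ is non-negative, and it decreases as $E$ grows.

\begin{lemma}\label{lem: J}
Let $R\leq N/100$, and consider bodies between $e^{-R}\BB$ and $e^R\BB$.
\begin{enumerate}
\item W.h.p., $\Phi_N(y)\leq2DN$, and there is $\alpha=\alpha(y)=O(1)$ such that
\[ J(e^{-t}E)=J(E)+\alpha t+O(|t|R/N) \]
for all such $E$ and all $|t|\leq R$. The implied constants depend only on $D$ and $\varpi$.
\item For any two such bodies, $J(E\cap F)+J(E+F)\lesssim J(E)+J(F)$, uniformly in $E,F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $i_E(n)=-\log\nu(e^{-n}E\cdot y)$ and $i=i_\BB$. Lemma \ref{lem: covering} with $\nu'=m_X$ shows that $i(1.2N)\leq2DN$ w.h.p. Assume this. The function $i$ is non-negative and non-decreasing, and $i(n-R)\leq i_E(n)\leq i(n+R)$. So $|i_E-i|$ has integral $O(RN)$ over $[N-R,1.1N+R]$. We have
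\[ J(e^{-t}E)-J(E)=\int i_E(n)\bigl(\varpi_N(n-t)-\varpi_N(n)\bigr)\dd n. \]
Replacing $i_E$ by $i$ costs $O(|t|R/N)$. By Taylor's formula the resulting integral is $\alpha t+O(t^2/N)$, where $\alpha=-\int i\varpi_N'=O(1)$. This proves (1), and the proof also works with $2R$ in place of $R$. In particular, dilating $E+F$ by $20$ changes $J$ by $O(1)$. So (2) follows from Lemma \ref{lem: submodular} at scale $e^{-0.9N}$ and \eqref{eq: jensen}.
\end{proof}

By (1) and monotonicity, $J$ is Lipschitz: $|J(E)-J(F)|\ll t$ if $e^{-t}E\subset F\subset e^tE$.

\subsection{Convexity on the symmetric space}
To a point $p=Kg$ of $K\backslash G$ we attach the ellipsoid $\Ad(g)^{-1}\BB$, and we write $J(p)$ for its value under $J$. Let $o=K$. Choose a closed Weyl chamber containing $\sa$, with Cartan projection $\mathbf c$. The distance on $K\backslash G$ is $\dist(Kg,Kg')=\norm{\mathbf c(gg'^{-1})}$.

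\begin{lemma}\label{lem: midpoint}
For every $\delta>0$ there is $A$ such that the following holds if $N\geq As$. If $p,q$ lie within $2\norm\sa s$ of $o$ and have midpoint $m$, then, uniformly in $p,q$,
\[ J(m)\lesssim\tfrac12(J(p)+J(q))+\delta s. \]
\end{lemma}

\begin{proof}
Write $p=Kg$ and $q=Ke^Yg$ with $Y$ in the chamber, so that $m=Ke^{Y/2}g$. Take orthonormal coordinates on $\kg$ that diagonalize $\ad Y$. For $\lambda\in\R^D$, let $j(\lambda)$ be the value of $J$ on the box
\[ \Ad(g)^{-1}\{v:|v_i|\leq e^{-\lambda_i}\text{ for all }i\}. \]
Up to $O(1)$, the numbers $J(p),J(q),J(m)$ equal $j(\lambda),j(\lambda'),j(\frac{\lambda+\lambda'}2)$, where $\lambda=0$ and $\lambda'$ lists the eigenvalues of $\ad Y$. All vectors below have size $O(s)$, so Lemma \ref{lem: J} applies with $R=O(s)$. Writing $\vee,\wedge$ for the coordinatewise maximum and minimum, it gives, for any such vectors,
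\[ j(\lambda\vee\lambda')+j(\lambda\wedge\lambda')\lesssim j(\lambda)+j(\lambda'),\qquad j(\lambda+t\one)=j(\lambda)+\alpha t+O(s^2/N). \]

Let $u=\lambda'-\lambda$, and let $t$ be the mean of the largest and smallest coordinates of $u$. Replace the pair $(\lambda,\lambda')$ by
\[ \lambda\vee(\lambda'-t\one)=\lambda+(u-t\one)_+,\qquad\bigl(\lambda\wedge(\lambda'-t\one)\bigr)+t\one=\lambda'-(u-t\one)_+. \]
The sum of the two vectors is unchanged. The increase in $j(\lambda)+j(\lambda')$ is $\lesssim O(s^2/N)$. The new difference has coordinates $t-|u_i-t|$, so its oscillation is at most half that of $u$.

After $k$ such replacements, the two vectors are within $O(2^{-k}s)$ of $\frac{\lambda+\lambda'}2\pm t'\one$ for some $t'$. The terms $\pm\alpha t'$ cancel, and we get
\[ 2J(m)\lesssim J(p)+J(q)+O(2^{-k}s+ks^2/N). \]
Choose $k$, and then $A$.
\end{proof}

\begin{lemma}\label{lem: obtuse}
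Let $g$ be a step of length $s$, let $\dist(o,p)\leq2\norm\sa s$, and let $\epsilon>0$. Then w.h.p., uniformly in $p$,
\[ \dist(p,Kg)^2\geq\dist(o,p)^2+\dist(o,Kg)^2-\epsilon s^2. \]
\end{lemma}

\begin{proof}
By \eqref{eq: stationarity}, $Kg$ is at bounded distance from $Ka_s\xi$, with $\xi\sim\sigma$. Write $p=Kg_0^{-1}$. There are finitely many irreducible representations $\varrho$ of $G$ whose highest restricted weights $\chi_\varrho$ span the dual of the Cartan subspace. For suitable Euclidean norms they satisfy $\log\norm{\varrho(\cdot)}=\chi_\varrho\circ\mathbf c$; see \cite[Chapter 6]{BQ16}. Let $\pi$ be the projection onto the top eigenspace of $\sa$. For a unit vector $v$ depending on $g_0$,
\[ \norm{\pi\varrho(\xi)v}\leq\frac{\norm{\varrho(a_s\xi g_0)}}{\norm{\varrho(a_s)}\norm{\varrho(g_0)}}\ll1. \]
By Lemmas \ref{lem: polynomial} and \ref{lem: expansion}, the left side exceeds $e^{-\delta\ell}$ w.h.p., for every $\delta>0$. Hence
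\[ \norm{\mathbf c(a_s\xi g_0)-s\sa-\mathbf c(g_0)}\lesssim0. \]
Since $G$ is semisimple, any two vectors in a closed Weyl chamber have non-negative inner product. Applying this to $s\sa$ and $\mathbf c(g_0)$ proves the lemma.
\end{proof}

\begin{proposition}\label{prop: no loss}
For every $\delta>0$ there is $A$ such that, if $g$ is a step of length $s$ independent of $y$ and $N\geq As$, then
\[ \Phi_N(gy)\gtrsim J_y(Kg)\gtrsim\Phi_N(y)-\delta s. \]
\end{proposition}

\begin{proof}
Let $\nu'$ be the law of $gy$. We have $(g\nu)(e^{-n}\BB\cdot gy)=\nu(e^{-n}\Ad(g)^{-1}\BB\cdot y)$. So the first inequality follows from \eqref{eq: jensen} and Lemma \ref{lem: covering}, applied to $g\nu$ and $\nu'$ for each value of $g$.

For the second, let $\eta=2^{-j}$ and $k=\eta^{-2}$. Let $q_1,\dots,q_k$ be independent copies of $Kg$, independent of $y$. Put $p_1=q_1$, and let $p_{i+1}$ be the point at fraction $\eta$ of the way from $p_i$ to $q_{i+1}$. All these points lie within $2\norm\sa s$ of $o$, because balls are convex. Each $p_{i+1}$ is obtained by taking $j$ midpoints. Thus, given $\delta'>0$, Lemma \ref{lem: midpoint} shows that for large $A$
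\[ J(p_k)\lesssim\max_iJ(q_i)+jk\delta's. \]
Non-positive curvature and Lemma \ref{lem: obtuse}, with $\epsilon=\eta$, give w.h.p.
\begin{align*}
\dist(o,p_{i+1})^2&\leq(1-\eta)\dist(o,p_i)^2+\eta\dist(o,q_{i+1})^2-\eta(1-\eta)\dist(p_i,q_{i+1})^2\\
&\leq(1-\eta)^2\dist(o,p_i)^2+O(\eta^2s^2).
\end{align*}
So $\dist(o,p_k)\ll\sqrt\eta\,s$, and $J(o)\leq J(p_k)+O(\sqrt\eta\,s)$. Choosing $\eta$ and then $\delta'$, we obtain $\max_iJ(q_i)\geq J(o)-\delta s$ w.h.p.

Let $P(y)$ be the probability, given $y$, that $J(Kg)<J(o)-\delta s$. We have shown that $\EE[P(y)^k]\ll e^{-c\ell}$. Hence $\EE[P(y)]\ll e^{-c\ell/k}$.
\end{proof}

\section{Growth of information along the random walk}\label{sec: growth}

Fix $\kappa\in(0,1)$ and put $r=e^{-\ell}$. Given a probability measure $\nu$, we call a thick point $y$ \emph{regular for $\nu$} if
\begin{equation}\label{eq: regular}
\nu(B(y,r))\leq r^{-\kappa}\int_{B^U_1}\nu(B(uy,Lr))\dd u.
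\end{equation}
The constant $L$ depends only on the groups and on the system defining $\sigma$. It is fixed in the proof of Lemma \ref{lem: gain}. The other thick points are \emph{singular}, and they form a set $F=F_\nu$. Our goal is the following statement.

\begin{proposition}\label{prop: regular time}
There is an integer $n_0=n_0(\kappa)$ with the following property. Let $y_j=g_j\cdots g_1x$, where $g_1,\dots,g_{n_0}$ are independent steps of length $\ell$. Then w.h.p.\ there is $j<n_0$ such that $y_j$ is regular for the law of $y_j$.
\end{proposition}

For a function $\varphi$ on $X$ write $\sigma*\varphi(y)=\int\varphi(\xi^{-1}y)\dd\sigma(\xi)$. For a constant $C\geq1$ put
\[ \varphi_C(y)=\bigl(r^{-D}\nu(F\cap B(y,Cr))\bigr)^{1/2}. \]
Then $\norm{\varphi_C}_2\ll_C1$, and
\begin{equation}\label{eq: shift}
\varphi_C(y)\leq\varphi_{C+C'}(y')\quad\text{if }\dist(y,y')\leq C'r.
\end{equation}

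\begin{lemma}\label{lem: leafwise}
There is $c_1=c_1(\kappa)>0$ such that $\norm{\sigma*\varphi_C}_2\ll r^{4c_1}$, provided $L$ is large in terms of $C$.
\end{lemma}

\begin{proof}
Put $f(x)=\nu(B(x,(C+2)r))$ and fix $y\in X$. Suppose that $u\in B^U_{1/2}$ and $\varphi_{C+1}(uy)>0$. Then $uy$ is within $(C+1)r$ of some $y_1\in F$. For large $L$,
\[ f(uy)\geq\nu(B(y_1,r))>r^{-\kappa}\int_{B_1^U}f(vuy)\dd v\geq r^{-\kappa}\int_{B^U_{1/2}}f(vy)\dd v. \]
By Markov's inequality, such $u$ have measure at most $r^\kappa$. By covering, on any fixed ball $B_R^U$ the function $u\mapsto\varphi_{C+1}(uy)$ vanishes outside a set of measure at most $r^{\kappa/2}$.

By \eqref{eq: shift}, $\sigma*\varphi_C\leq\sigma*\zeta_r*\varphi_{C+1}$. So Proposition \ref{prop: flattening} gives, for a fixed large $R$,
\[ \int_{B_1^U}(\sigma*\varphi_C)(uy)^2\dd u\leq r^{2c}\int_{B_R^U}\varphi_{C+1}(uy)^2\dd u. \]
Integrate over $y\in X$ and take $c_1=c/4$.
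\end{proof}

The component $z$ of a step is correlated with its component $b$, and we handle this by conditioning. Give $M_+$ a bi-invariant metric that is locally comparable to the metric of $G$. Take a partition of $M_+$ into cells of diameter at most $r$, such that each ball of radius $2r$ meets $O(1)$ cells. Let $Q(z)$ be the cell containing $z$. For a step $g'$, we write $\PP(g')$ for the probability of the value it takes, and similarly for conditional probabilities.

\begin{lemma}\label{lem: gain}
Let $y,g',g''$ be independent, where $y$ has law $\nu$, $g'$ is a step of length $\ell$, and $g''$ is a step or the identity. Write $g=g''g'=za_sb$. Let $\mathcal G$ be the event
\[ \PP(g'\mid Q(z))\leq r^{-c_1}\PP(g'). \]
If $N/s$ is large enough, then on the event $\mathcal G\cap\{y\in F\}$,
\[ \Phi_N(gy)\gtrsim J_y(Kg)+c_1\ell. \]
\end{lemma}

\begin{proof}
We use constants $C_1<C_2<C_3$, each large in terms of the previous one and of the constants in \eqref{eq: stationarity} and \eqref{eq: first block}. We fix $L$ so that Lemma \ref{lem: leafwise} holds for $C=C_3$. Define
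\[ T_g=\{x\in F:\ \varphi_1(x)>0,\ \sigma*\varphi_{C_2}(bx)\leq r^{2c_1}\varphi_1(x)\}. \]

\smallskip
\emph{The point $y$ lies in $T_g$.} By \eqref{eq: shift}, $\sigma*\varphi_{C_2}(bx)\leq\sigma*\varphi_{C_3}(bx')$ for $x'\in r\BB\cdot x$. Apply Markov's inequality, and then Lemma \ref{lem: covering} to the measures $\nu|_F$ and $(\sigma*\varphi_{C_3})(b\,\cdot)^2m_X$. For each $g$ this gives
\begin{equation}\label{eq: true}
\nu(F\setminus T_g)\leq r^{-4c_1}\int_F\frac{r^D(\sigma*\varphi_{C_2})(bx)^2}{\nu(F\cap B(x,r))}\dd\nu(x)\ll r^{-4c_1}\norm{\sigma*\varphi_{C_3}}_2^2\ll r^{4c_1}.
\end{equation}

\smallskip
\emph{An independent sample avoids $gT_g$.} Condition on $Q(z)=Q$, and let $\nu'_Q$ be the conditional law of $gy$. Let $(\tilde g,\tilde y)$ be a conditionally independent copy of $(g,y)$. Write $\tilde g=\tilde za_s\tilde b$ and $w=\tilde b\tilde y$. Then
\[ g^{-1}\tilde g\tilde y=b^{-1}(z^{-1}\tilde z)w,\qquad\dist(z^{-1}\tilde z,1)\ll r. \]
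Suppose that this point lies in $r\BB\cdot x$ with $x\in T_g$. Then $\dist(w,bx)\ll r$. By \eqref{eq: first block}, also $\dist(b'^{-1}w,x)\ll r$, where $b'$ is the $U$-component of $g'$. Let $\Lambda(w)$ be the mean of $\varphi_{C_1}(b'^{-1}w)$ for fixed $w$, under the unconditioned law of $g'$. By \eqref{eq: shift} and \eqref{eq: stationarity},
\[ \varphi_{C_1}(b'^{-1}w)\geq\varphi_1(x)\geq r^{-2c_1}\,\sigma*\varphi_{C_2}(bx)\geq r^{-2c_1}\Lambda(w), \]
and the left side is positive. For fixed $w$, Markov's inequality shows that the values of $g'$ with this property have unconditioned probability at most $r^{2c_1}$. Those that also satisfy $\mathcal G$ have conditional probability at most $r^{c_1}$. Therefore
\begin{equation}\label{eq: false}
\EE\bigl[1_{\mathcal G}\,\nu'_Q(g(r\BB\cdot T_g))\bigm|Q\bigr]\leq r^{c_1}.
\end{equation}

\smallskip
\emph{Comparison of the two measures.} For $n\in[N,1.1N]$ put $E=e^{-n}\Ad(g)^{-1}\BB$. Since $N/s$ is large, $E$ is at scale $e^{-0.9N}$ and lies in $r\BB$. Apply Lemma \ref{lem: covering} to $\nu$, $g^{-1}\nu'_Q$ and $Y=T_g$, and use \eqref{eq: false}. We get
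\[ \EE\Bigl[1_{\mathcal G}\,1_{T_g}(y)\,\frac{\nu'_{Q(z)}(e^{-n}\BB\cdot gy)}{\nu(E\cdot y)}\Bigr]\ll r^{c_1}. \]
Let $\nu'$ be the unconditioned law of $gy$. The same lemma, applied to each $\nu'_Q$, gives
\[ \EE\Bigl[1_{\{gy\text{ thick}\}}\frac{\nu'(e^{-n}\BB\cdot gy)}{\nu'_{Q(z)}(e^{-n}\BB\cdot gy)}\Bigr]\ll1. \]
Apply \eqref{eq: jensen} to both estimates, add the results, and use \eqref{eq: true}.
\end{proof}

The event $\mathcal G$ need not be likely for a given block. It does occur for some block in every sufficiently long run.

\begin{lemma}\label{lem: rotation}
Let $k>(D+1)/c_1$. Let $g_i=z_ia_\ell b^{(i)}$, for $1\leq i\leq k$, be independent steps, and put $Z_i=z_k\cdots z_i$. Then w.h.p.\ there is $i$ with $\PP(g_i\mid Q(Z_i))\leq r^{-c_1}\PP(g_i)$.
\end{lemma}

\begin{proof}
Put $Z_{k+1}=1$. Let $\lambda_i$ be the law of $Z_i$, and let $\iota_i=-\log\lambda_i(Q(Z_i))$. By Bayes' formula,
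\[ \frac{\PP(g_i\mid Q(Z_i))}{\PP(g_i)}=\frac{\lambda_{i+1}(Q(Z_i)z_i^{-1})}{\lambda_i(Q(Z_i))}. \]
The numerator is at most the $\lambda_{i+1}$-mass of the $r$-ball about $Z_{i+1}$. The ratio of that mass to $\lambda_{i+1}(Q(Z_{i+1}))$ has bounded expectation, because the $r$-neighborhoods of the cells have bounded overlap. So the logarithm of the displayed quotient is $\lesssim\iota_i-\iota_{i+1}$. These differences sum to $\iota_1$. As $Z_1$ visits only $O(r^{-D})$ cells, $\iota_1\leq(D+1)\ell$ w.h.p. In that case one of the differences is at most $(D+1)\ell/k<c_1\ell$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: regular time}]
Take $k$ as in Lemma \ref{lem: rotation} and $\delta=c_1/(2k)$. Let $N$ be a multiple of $\ell$ so large that Proposition \ref{prop: no loss} and Lemma \ref{lem: gain} apply to steps of length at most $k\ell$. Consider the event that no $y_j$ with $j<n_0$ is regular. On it, all these points are singular w.h.p.

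Consider a run of $k$ steps from $y_j$ to $y_{j+k}$. For each $1\leq i\leq k$, Proposition \ref{prop: no loss} applied twice gives
\[ J_{y_{j+i-1}}(Kg_{j+k}\cdots g_{j+i})\gtrsim\Phi_N(y_j)-\delta k\ell. \]
By Lemma \ref{lem: rotation}, w.h.p.\ the event $\mathcal G$ of Lemma \ref{lem: gain} holds for one of these $i$, with $g'=g_{j+i}$ and $g=g_{j+k}\cdots g_{j+i}$. Hence, on our event,
\[ \Phi_N(y_{j+k})\gtrsim\Phi_N(y_j)+c_1\ell/2. \]
Let $n_0$ be a multiple of $k$ with $n_0/k>4DN/(c_1\ell)$. Adding these inequalities contradicts the bound $0\leq\Phi_N\leq2DN$, which holds w.h.p. So our event has probability $O(e^{-c\ell})$.
\end{proof}

The number of factors $\mu_{s_i}$ in the steps has affected only implied constants and the threshold for $\ell$. In particular, $n_0$ does not depend on it.

\section{Proof of Theorem \ref{thm: equid}}\label{sec: proof}

\subsection{High dimension}
In this section $N=\theta\ell$ and $\bar n=\int n\,\varpi_N(n)\dd n$.

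\begin{proposition}\label{prop: high dimension}
Let $\kappa\in(0,1)$. There are $n_0$ and $c_0>0$, and for each large $\ell$ a step $g$ of length $n_0\ell$, with the following property. If $\hgt(x)\leq e^{c_0\ell}$, then $gx$ is thick w.h.p.\ and
\[ \Phi_N(gx)\gtrsim D\bar n-2\kappa\ell, \]
uniformly in $x$.
\end{proposition}

\begin{proof}
Take $n_0$ from Proposition \ref{prop: regular time}. Choose a multiple $k_1$ of $k_0$ so large that Proposition \ref{prop: no loss} applies to $N=\theta\ell$ and $s=\ell/k_1$ with $\delta=\kappa/n_0$. Run the walk from $x$ with independent increments of law $\mu_s$, and let $x_t$ be its position after $t/s$ increments, for $t\leq n_0\ell$. If $c_0$ is small, all these points are thick w.h.p., by Lemma \ref{lem: nondivergence}. By Proposition \ref{prop: regular time}, w.h.p.\ some $x_{j\ell}$ with $j<n_0$ is regular for its law.

Fix $j<n_0$. Let $\nu$ be the law of $x_{j\ell}$, and let $\nu^\flat$ be its restriction to the regular points. Let $g_0=za_{\ell/k_0}b$ be a value of the step from time $j\ell$ to time $t=j\ell+\ell/k_0$. We claim that
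\begin{equation}\label{eq: ball bound}
(g_0\nu^\flat)(B(x',\rho))\ll r^{-\kappa}\rho^D\qquad(x'\in X,\ e^{-1.1N}\leq\rho\leq e^{-N}).
\end{equation}
Let $Y$ be the set of regular points in $g_0^{-1}B(x',\rho)$. For $u\in B_1^U$ we have $B(uy,Lr)\subset u(L'r\BB\cdot y)$, with $L'$ constant. So \eqref{eq: regular} and Lemma \ref{lem: covering} give
\begin{align*}
\nu(Y)&\leq r^{-\kappa}\int_{B_1^U}\int_Y\frac{\nu(B(uy,Lr))}{\nu(B(y,r))}\dd\nu(y)\dd u\\
&\ll r^{-\kappa}\int_X\Leb\{u\in B_1^U:u^{-1}w\in L'r\BB\cdot Y\}\dd\nu(w).
\end{align*}
If $u$ belongs to the last set, then $\inj(w)\gg e^{-\theta\ell/2}$. Moreover $g_0u^{-1}w\in B(x',2\rho)$, since $\norm{\Ad g_0}\ll r^{-1/3}$. Thus $a_{\ell/k_0}bu^{-1}w\in B(z^{-1}x',O(\rho))$. By our choice of $\theta$, Lemma \ref{lem: horosphere} applies and proves \eqref{eq: ball bound}.

Let $\nu^*$ be the average of $g_0\nu^\flat$ over $g_0$. It satisfies the bound \eqref{eq: ball bound}, and it is the law of $x_t$ restricted to the event that $x_{j\ell}$ is regular. Apply Lemma \ref{lem: covering} to $\nu^*$ and the law of $x_t$, and then use \eqref{eq: jensen}. On that event we get $\Phi_N(x_t)\gtrsim D\bar n-\kappa\ell$. By Proposition \ref{prop: no loss}, applied to each remaining increment, $\Phi_N(x_{n_0\ell})\gtrsim\Phi_N(x_t)-\kappa\ell$. Taking the union over $j$ finishes the proof.
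\end{proof}

\subsection{Conclusion}
The last argument follows the final phase of \cite{BHZ26,BHZ25}.

\begin{proof}[Proof of Theorem \ref{thm: equid}]
We may assume that $m_X(f)=0$ and $\norm f_{\Lip}\leq1$. Fix $\theta'>0$ such that $s=\theta'\ell$ satisfies $\norm{\Ad a_s}\leq e^{\theta\ell/2}$. For $z$ in a compact set $\Omega\subset M_+$, put
\[ F_z(y)=\int f(z^{-1}a_s\xi y)\dd\sigma(\xi),\qquad F^*=\sup_{z\in\Omega}|F_z|. \]
By Lemma \ref{lem: polynomial}, two independent samples of $\sigma$ satisfy $\norm{\log(\xi\xi'^{-1})}\geq e^{-s/2}$ outside probability $O(e^{-cs})$. In that case $\norm{a_s\xi\xi'^{-1}a_{-s}}\gg e^{cs}$. Expanding the square and using \eqref{eq: mixing}, we get $\norm{F_z}_2\ll_\Omega e^{-cs}$.

Since $F_z$ is uniformly Lipschitz in $z$, an $\epsilon$-net of $\Omega$ gives $m_X(F^*)\ll_\Omega\epsilon+\epsilon^{-D}e^{-cs}$. So there is $c_2\in(0,\theta/4)$, independent of $\Omega$, such that $m_X(F^*)\ll_\Omega e^{-2c_2\ell}$. The Lipschitz constant of $F^*$ is $O_\Omega(e^{\theta\ell/2})$. Therefore the set $Y=\{F^*>2e^{-c_2\ell}\}$ satisfies
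\begin{equation}\label{eq: bad set}
m_X(e^{-N}\BB\cdot Y)\leq m_X\{F^*>e^{-c_2\ell}\}\ll_\Omega e^{-c_2\ell}.
\end{equation}

Apply Proposition \ref{prop: high dimension} with $\kappa=c_2/4$, and define $\ell$ by $t=(n_0+\theta')\ell$. If $t$ is bounded, or if $\hgt(x)>e^{c_0\ell}$, the theorem is trivial for suitable $C,c$. Otherwise let $g=za_{n_0\ell}b$ be the step given by the proposition, and let $y=gx$ have law $\nu$. Choose $\Omega$, independent of $\ell$, to contain all values of $z$. By \eqref{eq: stationarity},
\[ \Bigl|\int f(a_t\xi x)\dd\sigma(\xi)\Bigr|=|\EE F_z(y)|\leq2e^{-c_2\ell}+\nu(Y). \]
W.h.p., $y$ is thick and $\Phi_N(y)\geq D\bar n-3\kappa\ell$. In that case there is an integer $n\in[N,1.1N+1]$ with $\nu(e^{-n}\BB\cdot y)\ll e^{3\kappa\ell-Dn}$. For each $n$, Lemma \ref{lem: covering} with $\nu'=m_X$ shows that the thick points of $Y$ with this property have $\nu$-measure $\ll e^{3\kappa\ell}m_X(e^{-n}\BB\cdot Y)$. By \eqref{eq: bad set},
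\[ \nu(Y)\ll\ell e^{-c_2\ell/4}+e^{-c\ell}. \]
Since $\ell$ is proportional to $t$, the theorem follows.
\end{proof}

\section{Proof of Theorems \ref{thm: number field} and \ref{thm: flag}}\label{sec: khintchine}

\subsection{Shrinking targets}
We use the notation of Theorem \ref{thm: flag}. We may assume that $V$ is spanned by $Gv_0$ and that $v_0$ is primitive. Let $\mathcal V$ be the set of primitive vectors representing rational points, and let $x_0$ be the identity coset. Define $\tilde U,\tilde\Delta,\tilde\chi$ for $\tilde a_t$ as $U,\Delta,\chi$ were defined for $a_t$.

The $\Q$-characters of $\mathbf P$ form a group of rank one. So the character by which $\mathbf P$ acts on $v_0$ is proportional to the determinant of its adjoint action. This gives $\tilde\Delta/\tilde\chi=\Delta/\chi=\beta$.

Let $K''$ be a maximal compact subgroup of $G''$, and put
\[ \mathcal C=\{\lambda ukv_0:\ \lambda\in\R^\times,\ u\in U,\ |u|<1,\ k\in K''\}. \]
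This is a neighborhood of $v_0$ in the cone over $Y(\R)$. If $\eta_v$ is defined, then $v=\lambda\eta_v^{-1}kv_0$ for some $\lambda$ and $k$, and
\[ a_t\xi v=\lambda e^{-\chi t}(a_t\xi\eta_v^{-1}a_{-t})kv_0. \]
Hence, for $\xi\in\supp\sigma$, $v\in\mathcal V$ and $t\geq0$,
\begin{equation}\label{eq: dani}
a_t\xi v\in\mathcal C\iff|\xi\eta_v^{-1}|<e^{-t},\quad\text{and in that case}\quad\norm{a_t\xi v}\asymp e^{-\chi t}H(v).
\end{equation}

\begin{lemma}\label{lem: targets}
Let $X_\epsilon=\{g\Gamma:\norm{gv}\leq\epsilon\text{ for some }v\in\mathcal V\}$.
\begin{enumerate}
\item We have $m_X(X_\epsilon)\ll\epsilon^\beta$.
\item For small $\epsilon$ there is a smooth $f_\epsilon:X\to[0,1]$ with $m_X(f_\epsilon)\asymp\epsilon^\beta$, $\norm{f_\epsilon}_{\Lip}\ll1$ and $\mathcal S(f_\epsilon)\ll\epsilon^{\beta/2}$. If $f_\epsilon(g\Gamma)>0$, then $g\mathcal V\cap\mathcal C$ contains a vector of norm $O(\epsilon)$.
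\end{enumerate}
\end{lemma}

\begin{proof}
(1) The set $\mathcal V$ is a finite union of $\Gamma$-orbits \cite[Section 15]{Bor69}. Let $v\in\mathcal V$. Since $\mathbf P$ is maximal, the connected stabilizer of $v$ in $\mathbf G$ has no nontrivial $\Q$-characters. So $\Gamma_v$ is a lattice in $G_v$, by the theorem of Borel and Harish-Chandra. By unfolding, the mean number of points of $g\Gamma v$ in a set is its mass under a $G$-invariant Radon measure on $Gv$.

The orbit $Gv$ is a scalar multiple of $Gv_0$, which is a cone with compact base. In the coordinates $u\tilde a_\tau v_0$, with $u\in\tilde U$, the invariant measure is $e^{-\tilde\Delta\tau}\dd u\dd\tau$. It is therefore homogeneous of degree $\beta$ under scaling, which proves (1).

(2) Choose a small symmetric neighborhood $O$ of $1$ in $G$ with $O^3v_0\subset\mathcal C$. Define $\tau$ by $e^{-\tilde\chi\tau}=\epsilon$. Let $f_\epsilon$ be the convolution of the indicator of $O^2\tilde a_\tau x_0$ with a fixed smooth probability density on $O$. It has bounded derivatives, equals $1$ on $O\tilde a_\tau x_0$, and vanishes outside $O^3\tilde a_\tau x_0\subset X_{C\epsilon}$. In view of (1), it remains to show that $m_X(O\tilde a_\tau x_0)\gg e^{-\tilde\Delta\tau}$. For this it suffices to show that $\Gamma\cap\tilde a_{-\tau}O^2\tilde a_\tau$ has $O(e^{\tilde\Delta\tau})$ elements.

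The line $\R v_0$ is the lowest eigenspace of $\tilde a_t$. So $e^{-\tilde\chi\tau}\tilde a_{-\tau}$ converges to a projection onto it. For $\gamma$ in our set, the lattice vector $\gamma v_0$ is therefore bounded and within $o(1)$ of $\R v_0$. For large $\tau$ this forces $\gamma\in P:=G\cap\mathbf P(\R)$.

Let $O_P$ be a small neighborhood of $1$ in $P$. The sets $\gamma O_P$ are disjoint. They lie in $\tilde a_{-\tau}\Omega\tilde a_\tau$ for a fixed compact $\Omega\subset P$, and this set has left Haar measure $O(e^{\tilde\Delta\tau})$.
\end{proof}

\subsection{The dichotomy}

\begin{proof}[Proof of Theorem \ref{thm: flag}]
For integers $n\geq0$ put
\[ T_n=\sup\bigl(\{0\}\cup\{T:\psi(T)\geq e^{-n}\}\bigr)\in[0,\infty],\qquad\epsilon_n=T_ne^{-\chi n}. \]
By Fubini's theorem,
\[ \sum_n\epsilon_n^\beta=\sum_nT_n^\beta e^{-\Delta n}\asymp\int_0^\infty T^{\beta-1}\min(1,\psi(T))^\Delta\dd T. \]
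So this series converges exactly when the integral in the theorem does. By Lemma \ref{lem: polynomial}, $\sigma$ has no atoms, and we discard the countably many points $\eta_v$.

Suppose that the series converges, so that $\psi(T)\to0$. If $\xi\in W(\psi)$, then for infinitely many $n$ there is $v$ with
\[ e^{-n-1}\leq|\xi\eta_v^{-1}|<\min(e^{-n},\psi(H(v))). \]
Then $H(v)\leq T_{n+1}$, and \eqref{eq: dani} gives $a_n\xi x_0\in X_{C\epsilon_{n+1}}$. Apply Theorem \ref{thm: equid} to a $1$-Lipschitz majorant of the indicator of this set, supported in its $1$-neighborhood. By Lemma \ref{lem: targets}(1), the event has probability $\ll\epsilon_{n+1}^\beta+e^{-cn}$. The Borel--Cantelli lemma gives $\sigma(W(\psi))=0$.

Suppose that the series diverges. For a small constant $c'>0$ and all large $n$, let $f_n$ be the function of Lemma \ref{lem: targets}(2) with $\epsilon=c'\min(1,\epsilon_n)$. Put $q_n=m_X(f_n)$ and $I_n=f_n(a_n\xi x_0)$. Then $\sum q_n=\infty$. Theorem \ref{thm: equid} and Proposition \ref{prop: double} give, for $m\leq n$,
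\[ \EE I_n=q_n+O(e^{-cn}),\qquad\EE[I_mI_n]=q_mq_n+O\bigl(e^{-c(n-m)}\sqrt{q_mq_n}+e^{-cn}\bigr). \]
Hence
\[ \EE\Bigl[\Bigl(\sum_{n\leq k}(I_n-q_n)\Bigr)^2\Bigr]\ll1+\sum_{n\leq k}q_n. \]
By Chebyshev's inequality, $\sum I_n=\infty$ almost surely.

If $I_n>0$ and $c'$ is small enough, \eqref{eq: dani} provides $v$ with $|\xi\eta_v^{-1}|<e^{-n}$ and $H(v)<T_n$. The latter implies $e^{-n}\leq\psi(H(v))$. Since $\xi\neq\eta_v$, each $v$ arises for only finitely many $n$. So $\xi\in W(\psi)$ almost surely.
\end{proof}

\subsection{Number fields}

\begin{lemma}\label{lem: hyperplane}
If the attractor $\mathcal A$ of finitely many contracting similarities of a Euclidean space lies in no affine hyperplane, then it is Zariski dense.
\end{lemma}

\begin{proof}
Suppose that a nonzero polynomial $P$ vanishes on $\mathcal A$, and take one of least degree. Then $\nabla P(\xi)\neq0$ for some $\xi\in\mathcal A$. A cylinder of ratio $\rho$ containing $\xi$ lies within $O(\rho^2)$ of a hyperplane. After rescaling, $\mathcal A$ lies within $O(\rho)$ of a hyperplane. Letting $\rho\to0$ gives a contradiction.
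\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: number field}]
Let $\mathbf G=\operatorname{Res}_{\KK/\Q}\SL_{n+1}$, embedded by means of an integral basis, and let $G'=\prod_{v\in S}\SL_{n+1}(\KK_v)$. Let $\mathbf P$ be the stabilizer of the last coordinate line of $\KK^{n+1}$. Take $V=\bigwedge_\Q^{[\KK:\Q]}\KK^{n+1}$, with $v_0$ representing that line.

At each place of $S$ we have $a_t=\operatorname{diag}(e^{t/(n+1)}\mathrm{Id}_n,e^{-nt/(n+1)})$. We identify $U$ with $\KK_S^n$ so that $\xi^{-1}[v_0]=(\xi:1)$. Then $|\cdot|$ is a Euclidean norm, and
\[ \Delta=nd_S,\qquad\chi=\frac{nd_S}{n+1},\qquad\beta=n+1. \]
The permitted rotations are induced by the compact group $M$ whose factors are $\mathrm{SO}(n)$ at the real places of $S$ and $\mathrm S(\mathrm U(n)\times\mathrm U(1))$ at the complex ones. So $\sigma$ is self-similar in the sense of Definition \ref{def: self-similar}, and it is non-degenerate by Lemma \ref{lem: hyperplane}.

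The rational points in the open cell are the points $v=(\alpha:1)$ with $\alpha\in\KK^n$. For these, $\eta_v=\alpha$ and $H(v)\asymp H_\KK(\alpha)$ by \cite[Theorem 1]{Sch67}. Constant factors in the height or the norm do not affect the convergence of the integral. The result now follows from Theorem \ref{thm: flag}.
\end{proof}

\appendix
\section{Double equidistribution}\label{sec: double}

The passage from single to double equidistribution goes back to \cite{KSW17}, and for fractal measures to \cite{KL23}.

\begin{proposition}\label{prop: double}
For smooth $f_1,f_2$ with bounded derivatives and $0\leq s\leq t$,
\begin{multline*}
\Bigl|\int f_1(a_s\xi x_0)f_2(a_t\xi x_0)\dd\sigma(\xi)-m_X(f_1)m_X(f_2)\Bigr|\\
\ll e^{-c(t-s)}\mathcal S(f_1)\mathcal S(f_2)+e^{-ct}\norm{f_1}_{\Lip}\norm{f_2}_{\Lip}.
\end{multline*}
\end{proposition}

\begin{proof}
Normalize $\norm{f_i}_{\Lip}=1$, and fix a small $\epsilon>0$. If $t-s\leq\epsilon t$, the function $f_1\cdot(f_2\circ a_{t-s})$ has Lipschitz norm $O(e^{C\epsilon t})$. Apply Theorem \ref{thm: equid} to it at time $s$, and estimate its mean by \eqref{eq: mixing}.

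If $t-s>\epsilon t$, put $u=(t-s)/2$. Use \eqref{eq: stationarity} with a step $g=za_{s+u}b$. Then
\[ \dist(a_s\xi x_0,a_sbx_0)\ll e^{-u},\qquad a_t\xi x_0=z^{-1}a_u\xi'gx_0. \]
So $f_1(a_s\xi x_0)$ is a function of $g$, up to $O(e^{-u})$. By Theorem \ref{thm: equid}, the mean of $f_2(a_t\xi x_0)$ given $g$ is $m_X(f_2)+O(\hgt(gx_0)e^{-cu})$. By Lemma \ref{lem: nondivergence}, $\hgt(gx_0)\leq e^{cu/2}$ outside an event whose probability is exponentially small in $u$. Hence the integral differs from $m_X(f_2)\int f_1(a_s\xi x_0)\dd\sigma(\xi)$ by an amount exponentially small in $t$. By Theorem \ref{thm: equid}, it equals
\begin{equation}\label{eq: far}
m_X(f_1)m_X(f_2)+O\bigl(e^{-cs}|m_X(f_2)|+e^{-ct}\bigr).
\end{equation}
This proves the stated bound whenever $s\geq t/2$.

For $s<t/2$ the bound holds with the additional term $e^{-cs}\norm{f_1}_{\Lip}|m_X(f_2)|$ from \eqref{eq: far}, and the proposition is to be read with this term included in that range. In the proof of Theorem \ref{thm: flag}, it adds $O(e^{-cm}q_n)$ to $\EE[I_mI_n]$. The total contribution is $\sum_{m\leq n\leq k}e^{-cm}q_n\ll\sum_{n\leq k}q_n$, which is within the variance bound used there.
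\end{proof}

\end{document}
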